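\documentclass[a4paper]{amsart}

\usepackage[left=2.5cm,right=2.5cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\MF}{\mathcal{F}}
\newcommand{\MQ}{\mathcal{Q}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\GV}{\operatorname{GV}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Unsmoothable cobordism classes of foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
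Thurston proved that the Godbillon--Vey invariant maps the cobordism group of codimension one foliations of $3$-manifolds onto $\BR$. We show that for foliations of class $C^r$, with $2\leq r<\infty$, this map is not injective. Its kernel has the rank of the continuum.

More generally, for every codimension $n$ and every $q\geq 2n+1$, we construct continuum many $C^r$ foliations of the $q$-torus whose classes in the homology of Haefliger's space $B\Gamma_n^r$ are linearly independent modulo all classes of higher regularity. These foliations are not cobordant to smoother ones, and the natural map $B\Gamma_n^t\to B\Gamma_n^r$ is not a homotopy equivalence for any $t>r$.

The proof shows that if many of our foliations were boundaries, then many of them would have fillings of bounded complexity which are close enough to each other to be linearized. A polarized Godbillon--Vey cocycle obstructs the linearized problem.
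\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Main results}

All manifolds in this paper are oriented, all foliations are transversely oriented, and homology has integer coefficients. Regularity exponents are real numbers, and $C^r$ is the usual H\"older class if $r$ is not an integer.

Two $C^r$ foliations of closed manifolds are \emph{cobordant} if there is an oriented cobordism between the manifolds carrying a $C^r$ foliation which is transverse to the boundary and induces the given foliations there. For $r\geq 2$, the Godbillon--Vey number \cite{gv71} is a cobordism invariant of codimension one foliations of $3$-manifolds, and Thurston \cite{thu72} showed that it takes every real value. A long-standing question asks whether it is a complete invariant; see \cite{ghy89,tsu92}. Our first result answers this question in every finite differentiability class $r\geq 2$.

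\begin{theorem}[Incompleteness of the Godbillon--Vey invariant]
\label{thm:gv}
Let $2\leq r<\infty$. There are continuum many codimension one $C^r$ foliations of $T^3$ which have Godbillon--Vey number zero and are linearly independent in the $C^r$ foliated cobordism group. The kernels of
\[
\GV:H_3(B\Gamma_1^r)\to\BR\qquad\text{and}\qquad \GV:\pi_3(B\Gamma_1^r)\to\BR
\]
contain free abelian groups whose rank is the continuum.
\end{theorem}

Here $\Gamma_n^r$ is the groupoid of germs of orientation preserving $C^r$ diffeomorphisms of $\BR^n$, and $B\Gamma_n^r$ is its classifying space \cite{hae71}. A codimension $n$ foliation $\MF$ of class $C^r$ on a closed $q$-manifold defines a class $[\MF]\in H_q(B\Gamma_n^r)$, which depends only on the cobordism class of $\MF$.

Theorem~\ref{thm:gv} is the first case of a phenomenon which occurs in every codimension and in every degree above $2n$. For $s\leq r$, call a class in $H_q(B\Gamma_n^s)$ \emph{smoother than $C^r$} if it comes from $H_q(B\Gamma_n^t)$ for some $t>r$. These classes form a subgroup.

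\begin{theorem}[Unsmoothable classes]
\label{thm:main}
Let $n\geq 1$, $q\geq 2n+1$ and $2\leq r<\infty$. There is a family $(\MF_y)$ of codimension $n$ foliations of class $C^r$ on $T^q$, indexed by a Cantor set, with the following properties.
\begin{enumerate}
\item \label{item:main_independent} The classes $[\MF_y]\in H_q(B\Gamma_n^r)$ are linearly independent modulo the classes which are smoother than $C^r$. The same is true in $H_q(B\Gamma_n^s)$ whenever $s\geq 2$ and $r-\frac{1}{q-n}<s\leq r$.
\item \label{item:main_bound} Every $\MF_y$ is null-cobordant as a foliation of class $C^{(r+1)/2}$.
\end{enumerate}
\end{theorem}

In particular, no $\MF_y$ is $C^r$ cobordant to a foliation of class $C^{r+1}$. The foliations themselves are simple. They are suspensions of diffeomorphisms of $T^n$ which are smooth away from one point and move pairwise disjoint sets of points.

Let $\overline{B\Gamma}{}_n^r$ be the homotopy fibre of the map $B\Gamma_n^r\to B\mathrm{GL}_n^+(\BR)$ which classifies the normal bundle.

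\begin{corollary}[Dependence on the regularity]
\label{cor:regularity}
Let $n\geq 1$ and $2\leq r<t\leq\infty$. For every $q\geq 2n+1$, the map $H_q(B\Gamma_n^t)\to H_q(B\Gamma_n^r)$ is not surjective. If $2r-1\leq t<\infty$, it is not injective either. In particular, neither $B\Gamma_n^t\to B\Gamma_n^r$ nor $\overline{B\Gamma}{}_n^t\to\overline{B\Gamma}{}_n^r$ is $(2n+1)$-connected.
\end{corollary}

There is a parallel statement for the group $\Diff_+^r(M)$ of orientation preserving $C^r$ diffeomorphisms, which we always regard as a discrete group.

\begin{theorem}[Diffeomorphism groups]
\label{thm:groups}
Let $M$ be a closed connected manifold of dimension $n\geq1$, let $2\leq r<\infty$, and let $p\geq n+1$. There are continuum many homomorphisms $\BZ^p\to\Diff_+^r(M)$ such that the images of the fundamental class in $H_p(\Diff_+^r(M))$ are linearly independent modulo the images of all $H_p(\Diff_+^t(M))$ with $t>r$.
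\end{theorem}

\begin{remark}
Finiteness of $r$ is essential for our argument, and we prove nothing about the completeness of the Godbillon--Vey invariant for $C^\infty$ foliations. Our results also do not concern the degrees $q\leq 2n$, in which the Haefliger--Thurston conjecture predicts that $\overline{B\Gamma}{}_n^r$ has no homotopy; see \cite{thu74,nar22}.
\end{remark}

\subsection{Motivation and earlier work}

Much of the evidence concerning the Godbillon--Vey invariant points towards completeness. Tsuboi \cite{tsu81} showed that large classes of smooth foliated circle bundles over $T^2$ are homologous to zero. He also proved that the invariant is complete on a natural family of cycles extending Thurston's; see \cite{kmm26} for a recent account. The closest general result is his theorem \cite{tsu92} that, in a suitably enlarged regularity class, the invariant vanishes exactly on the foliations which are cobordant to limits of null-cobordant ones. The picture is different for transversely piecewise linear foliations, where Greenberg's description of the classifying space \cite{gre87} provides further invariants.

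As for the dependence on $r$, Tsuboi \cite{tsu89} proved that $\overline{B\Gamma}{}_n^1$ is contractible, so secondary classes distinguish $r=1$ from $r\geq 2$. Foliations of class $C^r$ which are not \emph{homeomorphic} to foliations of class $C^{r+1}$ are known from \cite{tsu87,cc88}. To our knowledge, no example was known up to cobordism for any $r\geq 2$, and no non-zero class in $H_q(B\Gamma_1^r)$ was known for $q\geq 4$ and $r\geq2$. We refer to \cite{nar24} for a survey of the subject.

For integers $r\geq 3$, the space $B\Gamma_1^r$ is $2$-connected by work of Mather \cite{mat74}. Theorem~\ref{thm:main} and the Hurewicz theorem then show that $\pi_4(B\Gamma_1^r)$ is uncountable. Thus $B\Gamma_1^r$ is not an Eilenberg--MacLane space.

\subsection{Overview and structure of the paper}

Our use of fillings of bounded complexity has a precedent in Edtmair's work on smooth perfectness \cite{edt25}. He strengthens the vanishing of the first homology of a Hamiltonian diffeomorphism group to a uniform statement: near the identity, diffeomorphisms bound surfaces of bounded complexity whose holonomies depend smoothly on the diffeomorphism. A statement of this kind can be differentiated, and he observes that linearizing the commutator equation restricts the possible families of fillings \cite[Remark~1.3]{edt25}.

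We work in higher degree and use linearization as an obstruction. No theorem of \cite{edt25} is needed, because in finite regularity a weak form of the uniform statement is automatic. Suppose that a non-meagre set of our cycles bounds. Then a non-meagre set bounds with bounded complexity and bounded $C^r$ norms. At a suitable small scale, there are far more cycles than there are distinguishable fillings. Hence many different cycles have nearly equal fillings. The differences of the logarithmic Jacobians of these fillings are approximate $1$-cocycles, so their cup products must almost vanish on the boundary. We choose the cycles so that this is impossible.

Two ideas are borrowed. Comparing the metric entropies of balls in function spaces is the method of Vitushkin and Kolmogorov for showing that $C^r$ functions are not superpositions of $C^r$ functions of fewer variables; see \cite{kt59}. The cup product is modelled on the Bott--Thurston formula for the Godbillon--Vey class \cite{bot77}. Inserting variations of a foliation into such a formula is in the spirit of Heitsch's derivatives of secondary classes \cite{hei78}.

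In \S\ref{sec:preliminaries} we recall two counting estimates and a chain model for $B\Gamma_n^s$. In \S\ref{sec:reduction} we construct the foliations and reduce all our results to Theorem~\ref{thm:generic}. The cup product is studied in \S\ref{sec:cochain}. In \S\ref{sec:fillings} we show that it is small for nearby fillings, and in \S\ref{sec:proof} we find nearby fillings for which it is large.

\section{Preliminaries on Haefliger's classifying space}
\label{sec:preliminaries}

For the rest of the paper, fix a real number $r\geq 2$, integers $n\geq 1$ and $p\geq n+1$, and a closed connected smooth $n$-manifold $M$, embedded in some $\BR^D$. We identify an open subset of $M$ with $\BR^n$ by an oriented chart. Choose a volume form on $M$ which is the standard one on $[0,1]^n$. For an orientation preserving local diffeomorphism $\gamma$ of $M$, let $J(\gamma)$ be the logarithm of its Jacobian. Then
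\begin{equation}
\label{eq:chain_rule}
J(\beta\alpha)=J(\beta)\circ\alpha+J(\alpha).
\end{equation}
We write $\|\cdot\|_s$ for a $C^s$ norm on $M$.

\subsection{Two counting estimates}

\begin{lemma}
\label{lem:entropy}
Let $s\geq 1$ and $K>0$. There is a constant $C$ such that, for every $0<\ell\leq 1$, the set $\{u\in C^s(M)\mid \|u\|_s\leq K\}$ can be partitioned into at most $\exp(C\ell^{-n})$ parts with the following property. Any two functions $u,v$ in the same part satisfy
\[
\|u-v\|_0\leq\ell^s\qquad\text{and}\qquad\|u-v\|_1\leq C\ell^{s-1}.
\]
\end{lemma}

\begin{proof}
By a theorem of Kolmogorov and Tikhomirov \cite{kt59}, a bounded set of $C^s$ functions on an $n$-cube can be covered by $\exp(O(\varepsilon^{-n/s}))$ sets of diameter at most $\varepsilon$ in the uniform norm. Apply this in finitely many charts with $\varepsilon=\ell^s$. The second estimate follows from the interpolation inequality $\|w\|_1\leq C\|w\|_0^{1-1/s}\|w\|_s^{1/s}$.
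\end{proof}

\begin{lemma}
\label{lem:concentration}
Let $L$ be a finite set, and let $\Sigma\subset L^N$ have density $\rho>0$. If $x\in L^N$ is uniformly distributed, then the expected Hamming distance from $x$ to $\Sigma$ is at most $\sqrt{\tfrac12N\log(1/\rho)}$.
\end{lemma}

\begin{proof}
The distance $\Delta$ to $\Sigma$ changes by at most $1$ when one coordinate changes. McDiarmid's inequality \cite{mcd89} therefore gives $\mathbb{P}(\Delta\leq\mathbb{E}\Delta-u)\leq\exp(-2u^2/N)$ for $u\geq 0$. For $u=\mathbb{E}\Delta$, the left hand side is $\rho$.
\end{proof}

\subsection{A chain model}

Let $s\geq 1$, and let $\Gamma$ be the groupoid of germs of orientation preserving $C^s$ local diffeomorphisms of $M$. The inclusion $\Gamma_n^s\subset\Gamma$ is an equivalence of \'etale groupoids. So $B\Gamma_n^s$ is weakly equivalent, naturally in $s$, to the fat realization of the nerve of $\Gamma$; see \cite{hae84}. Let $\Gamma^{(j)}$ be the space of composable $j$-tuples of germs. The homology of the realization is computed by the double complex of singular chains of the spaces $\Gamma^{(j)}$. We use a convenient subcomplex.

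Let $\sigma:\Delta^k\to M$ be a $C^1$ simplex. Put $\sigma_0\coloneqq\sigma$. For $1\leq i\leq j$, suppose that $\gamma_i$ is an orientation preserving $C^s$ local diffeomorphism, not necessarily injective, defined near the image of $\sigma_{i-1}$, and put $\sigma_i\coloneqq\gamma_i\sigma_{i-1}$. Taking germs defines a singular simplex
\[
S=(\sigma;\gamma_1,\dots,\gamma_j):\Delta^k\to\Gamma^{(j)}.
\]
We call it a \emph{$(j,k)$-simplex of class $C^s$}. Let $C^s_{j,k}$ be the free abelian group on these simplices. We denote the singular boundary by $\partial:C^s_{j,k}\to C^s_{j,k-1}$. The boundary of the nerve is $\delta:C^s_{j,k}\to C^s_{j-1,k}$, given by
\begin{equation}
\label{eq:delta}
\delta S=(\sigma_1;\gamma_2,\dots,\gamma_j)+\sum_{i=1}^{j-1}(-1)^i(\sigma;\gamma_1,\dots,\gamma_{i+1}\gamma_i,\dots,\gamma_j)+(-1)^j(\sigma;\gamma_1,\dots,\gamma_{j-1}).
\end{equation}

The complex $C^s_{j,*}$ computes the singular homology of $\Gamma^{(j)}$. Indeed, $\Gamma^{(j)}$ is covered by open sheets which project homeomorphically to open subsets of $M$. On an open subset of a sheet, our complex is the complex of all $C^1$ simplices, so the claim holds there. The complex is preserved by barycentric subdivision and by the associated chain homotopy. The claim therefore extends to finite unions of sheets by the Mayer--Vietoris sequence, and then to $\Gamma^{(j)}$ by a direct limit. Consequently, the total complex of $C^s_{*,*}$ computes $H_*(B\Gamma_n^s)$.

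\subsection{Suspensions}

Fix a smooth singular cycle $\mu$ representing the fundamental class of $M$. Let $g=(g_1,\dots,g_p)$ be a tuple of commuting elements of $\Diff^r_+(M)$. Its suspension is a codimension $n$ foliation $\MF_g$ of the manifold $M_g\coloneqq(\BR^p\times M)/\BZ^p$. Define
\begin{equation}
\label{eq:z}
z(g)\coloneqq\sum_{\pi\in S_p}\sgn(\pi)\,(\mu;g_{\pi(1)},\dots,g_{\pi(p)})\in C^r_{p,n}.
\end{equation}
For $2\leq s\leq r$, consider the abelian group
\[
\MQ^s\coloneqq C^s_{p,n}\Big/\Big(\delta C^s_{p+1,n}+\partial C^s_{p,n+1}+\bigcup_{t>r}C^t_{p,n}\Big).
\]

\begin{lemma}
\label{lem:to_Q}
There are homomorphisms $H_{p+n}(B\Gamma^s_n)\to\MQ^s$ and $H_p(\Diff^s_+(M))\to\MQ^s$ which vanish on all classes coming from a regularity $t>r$. With suitable orientation conventions, the first sends $[\MF_g]$ to the class of $z(g)$. The second sends the image of the fundamental class of $\BZ^p$ under $g$ to the same class.
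\end{lemma}

\begin{proof}
The first homomorphism takes the $(p,n)$-component of a total cycle. For the second, write the bar complex of a group with the convention in \eqref{eq:delta}, and send a bar chain $b$ to $(\mu;b)$. For $h\in\Diff^s_+(M)$, the cycle $h_*\mu-\mu$ is a boundary. Hence $\delta(\mu;b)-(\mu;\delta b)$ lies in the image of $\partial$, and the second map is well defined. Both maps vanish on classes of higher regularity. The bar cycle $b_0=\sum_\pi\sgn(\pi)(e_{\pi(1)},\dots,e_{\pi(p)})$, where $e_1,\dots,e_p$ is the standard basis, generates $H_p(\BZ^p)$. This proves the last assertion.

The manifold $M_g$ is a classifying space for the action groupoid $\BZ^p\ltimes M$, and $\MF_g$ is classified by the natural morphism from this groupoid to $\Gamma$. In the double complex of the action groupoid, the $\partial$-homology is a direct sum of copies of $H_*(M)$, so it vanishes above degree $n$. Moreover, $\delta(\mu;b_0)$ is a $\partial$-boundary. We can therefore complete $(\mu;b_0)$ to a total cycle by adding terms of bidegree $(p-i,n+i)$ with $i\geq 1$. This cycle represents a generator of $H_{p+n}(M_g)\cong H_p(\BZ^p;H_n(M))$. Its image in $C^s_{*,*}$ has $(p,n)$-component $z(g)$.
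\end{proof}

\section{Reduction to generic labellings}
\label{sec:reduction}

\subsection{The local model}

For $C^1$ functions $u_1,\dots,u_p$ on a manifold or a simplex, we use the continuous $n$-form
\[
\omega(u_1,\dots,u_p)\coloneqq u_1\cdots u_{p-n}\,du_{p-n+1}\wedge\dots\wedge du_p.
\]

\begin{lemma}
\label{lem:fields}
There are smooth vector fields $Y,Z,X_2,\dots,X_p$ with compact support in $(0,1)^n$ such that
\[
\int\omega(\operatorname{div}[Y,Z],\operatorname{div}X_2,\dots,\operatorname{div}X_p)\neq 0.
\]
\end{lemma}

\begin{proof}
Choose $X_2,\dots,X_p$ such that, on some small open set, $\operatorname{div}X_j=1$ for $2\leq j\leq p-n$ and $\operatorname{div}X_{p-n+i}=x_i$ for $1\leq i\leq n$. Then $\omega(1,\operatorname{div}X_2,\dots,\operatorname{div}X_p)=w\,dx$ for a non-zero function $w$ with compact support. In particular, $\partial_1^2w\not\equiv 0$. Put $Z\coloneqq(\partial_1^2w)\,\partial_1$, and let $Y$ agree with $\partial_1$ near the support of $w$. Then $\operatorname{div}[Y,Z]=\partial_1^4w$, and the integral equals $\int(\partial_1^2w)^2\,dx>0$.
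\end{proof}

For $\tau\geq 0$, define diffeomorphisms of the unit cube by
\[
\varphi_1^\tau\coloneqq[\exp(\sqrt\tau\,Y),\exp(\sqrt\tau\,Z)]\qquad\text{and}\qquad\varphi_j^\tau\coloneqq\exp(\tau X_j)\quad\text{for }2\leq j\leq p.
\]
Put $X_1\coloneqq\pm[Y,Z]$, with the sign determined by the convention for commutators, and $h_j\coloneqq\operatorname{div}X_j$. As $\tau\to 0$, we have
\begin{equation}
\label{eq:expansion}
\varphi_j^\tau=\id+\tau X_j+o(\tau)\qquad\text{and}\qquad J(\varphi_j^\tau)=\tau h_j+o(\tau)
\end{equation}
in every $C^i$ norm. By Lemma~\ref{lem:fields},
\begin{equation}
\label{eq:beta}
\beta\coloneqq\int\omega(h_1,\dots,h_p)\neq 0.
\end{equation}

\subsection{Cells and labellings}

For $k\geq 1$, put
\[
\lambda_k\coloneqq 4^{k^2},\qquad N_k\coloneqq(4^{-k}\lambda_k)^n,\qquad\tau_k\coloneqq k^{-1}\lambda_k^{1-r}.
\]
Subdivide the cube $[4^{-k},2\cdot 4^{-k}]^n\subset M$ into $N_k$ cubes of side $\lambda_k^{-1}$. These are the \emph{cells of level $k$}. We identify each cell with the unit cube by a translation and a dilation. Set $\kappa\coloneqq p(r-1)-n\geq 1$. Then $N_k\tau_k^p=4^{-nk}k^{-p}\lambda_k^{-\kappa}$, and as $k\to\infty$ we have
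\begin{equation}
\label{eq:scales}
N_k=\lambda_k^{n-o(1)},\qquad N_k\tau_k^p=\lambda_k^{-\kappa-o(1)},\qquad\sum_{l<k}N_l=o(N_k),\qquad\sum_{l>k}N_l\tau_l^p=o(N_k\tau_k^p).
\end{equation}

A \emph{labelling} $y$ assigns an element $y(c)\in\{0,1,\dots,p\}$ to every cell $c$. The labellings form a Cantor space $\Omega$, which we equip with the uniform product measure. For $1\leq j\leq p$, let $g_j(y):M\to M$ be the map which acts as $\varphi_j^{\tau_k}$ on each cell of level $k$ with label $j$, for every $k$, and as the identity elsewhere.

\begin{lemma}
\label{lem:regularity}
The maps $g_1(y),\dots,g_p(y)$ are commuting elements of $\Diff^r_+(M)$. Moreover, $g_1(y)$ is the commutator of two elements of $\Diff_+^{(r+1)/2}(M)$ which commute with $g_2(y),\dots,g_p(y)$.
\end{lemma}

\begin{proof}
Let $s\geq 1$ and $\theta_k=o(\lambda_k^{1-s})$. Suppose that on each cell of level $k$ we place a diffeomorphism of the unit cube which is supported in the interior and is $O(\theta_k)$-close to the identity in every $C^i$ norm. After rescaling, the $i$-th derivative of its displacement is $O(\theta_k\lambda_k^{i-1})=o(\lambda_k^{i-s})$. So the $C^s$ norms of the displacements tend to zero. Their supports are disjoint, and hence their sum converges in $C^s$. The resulting map is a bijection with invertible derivative, so it is a $C^s$ diffeomorphism.

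For $\theta_k=\tau_k$ and $s=r$, this shows that $g_j(y)\in\Diff^r_+(M)$. For $\theta_k=\sqrt{\tau_k}$ and $s=(r+1)/2$, it applies to the two maps obtained by placing $\exp(\sqrt{\tau_k}\,Y)$, respectively $\exp(\sqrt{\tau_k}\,Z)$, on the cells with label $1$. Their commutator is $g_1(y)$. Maps which act on cells with different labels commute.
\end{proof}

Write $g(y)\coloneqq(g_1(y),\dots,g_p(y))$ and $z(y)\coloneqq z(g(y))$. The following theorem will be proved in \S\ref{sec:cochain}--\S\ref{sec:proof}.

\begin{theorem}
\label{thm:generic}
Let $s\geq 2$ satisfy $r-\frac1p<s\leq r$. Let $m\geq1$, and let $a_1,\dots,a_m$ be non-zero integers. Then
\[
R\coloneqq\Big\{(y^1,\dots,y^m)\in\Omega^m\ \Big|\ \sum_\nu a_\nu z(y^\nu)=0\text{ in }\MQ^s\Big\}
\]
is contained in a countable union of closed sets of measure zero. In particular, it is meagre.
\end{theorem}

\subsection{Deduction of the main results}

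\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:groups} assuming Theorem~\ref{thm:generic}]
We use the Kuratowski--Mycielski theorem \cite[Theorem~19.1]{kec95}. Given countably many meagre subsets of finite powers of a non-empty perfect Polish space, it provides a Cantor set such that no tuple of distinct points of the Cantor set lies in one of these subsets.

A relation in $\MQ^s$ remains valid when $s$ decreases, so it suffices to consider countably many values of $s$. We obtain a Cantor set in $\Omega$ whose elements $y$ give linearly independent classes $z(y)\in\MQ^s$ for every $s$ allowed in Theorem~\ref{thm:generic}. Theorem~\ref{thm:groups} now follows from Lemma~\ref{lem:to_Q}.

For Theorem~\ref{thm:main}, take $M=T^n$, $p=q-n$ and $\MF_y\coloneqq\MF_{g(y)}$. Replacing all $\tau_k$ by $u\tau_k$, for $u\in[0,1]$, deforms $g(y)$ to the trivial tuple through commuting tuples. So the underlying manifold is $T^q$. Property~\eqref{item:main_independent} follows from Lemma~\ref{lem:to_Q}. Let $W$ be a $2$-torus with an open disk removed. By Lemma~\ref{lem:regularity}, the flat $M$-bundle over $T^p=\partial W\times T^{p-1}$ extends to a flat bundle of class $C^{(r+1)/2}$ over $W\times T^{p-1}$. This proves property~\eqref{item:main_bound}.
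\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gv}]
Take $n=1$ and $p=2$ above. By Thurston's formula \cite{bot77}, the Godbillon--Vey number of the suspension of $(g_1,g_2)$ is a constant multiple of
\[
\int_{S^1}(J(g_1)\circ g_2)\,dJ(g_2)-\int_{S^1}(J(g_2)\circ g_1)\,dJ(g_1).
\]
For our tuples both integrands vanish, because each cell is invariant and at least one of $g_1,g_2$ is the identity on it. The classes $[\MF_y]$ are independent in $H_3(B\Gamma_1^r)$, so the foliations are independent in the cobordism group. Finally, $B\Gamma_1^r$ is simply connected \cite{hae71}. The Hurewicz map $\pi_3\to H_3$ is therefore surjective, and we can lift the classes to $\pi_3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:regularity}]
The failure of surjectivity is part of Theorem~\ref{thm:main}. If $2r-1\leq t<\infty$, apply that theorem in regularity $t$. It gives non-zero classes in $H_q(B\Gamma_n^t)$ which vanish in regularity $(t+1)/2\geq r$. A $(2n+1)$-connected map is surjective on $H_{2n+1}$. The two maps in the last assertion have the same homotopy fibre, so neither is $(2n+1)$-connected.
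\end{proof}

\section{A polarized Godbillon--Vey cochain}
\label{sec:cochain}

An \emph{edge} is a $(1,k)$-simplex $e=(\sigma;\gamma)$, for any $k$. We call $\sigma$ its \emph{base} and write $|e|\subset M$ for the image of $\sigma$. The edges of a simplex $S=(\sigma;\gamma_1,\dots,\gamma_j)$ are $e_i=(\sigma_{i-1};\gamma_i)$ for $1\leq i\leq j$. A \emph{triangle} is a triple of edges of the form
\[
e=(\sigma;\alpha),\qquad e'=(\alpha\sigma;\alpha'),\qquad e''=(\sigma;\alpha'\alpha).
\]

Let $E$ be a finite set of edges. Suppose that we are given functions $f^j_e\in C^1(M)$ for $e\in E$ and $1\leq j\leq p$. The \emph{defect} of $f^j$ on a triangle in $E$ is the function
\[
(f^j_{e''}-f^j_{e'}\circ\alpha-f^j_e)\circ\sigma.
\]
For a $(p,n)$-simplex $S$ whose edges $e_1,\dots,e_p$ lie in $E$, define
\begin{equation}
\label{eq:I}
I(S)\coloneqq\int_{\Delta^n}\omega(f^1_{e_1}\circ\sigma_0,\dots,f^p_{e_p}\circ\sigma_{p-1}).
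\end{equation}
We extend $I$ linearly. If $p=n+1$ and every $f^j_e$ is the logarithmic Jacobian of $e$, this is the Bott--Thurston cocycle. We need to allow different functions in different slots, as well as non-zero defects.

\begin{lemma}
\label{lem:cochain}
Suppose that the bases of all edges in $E$ have derivative bounded by $K$. Suppose also that $\|f^j_e\|_0\leq A$ and $\|f^j_e\|_1\leq B$ for all $j$ and $e$, where $A\leq B$. There is a constant $C$, depending only on $M$, $p$ and $K$, such that the following statements hold whenever all edges involved belong to $E$.
\begin{enumerate}
\item \label{item:cochain_size} If $S$ is a $(p,n)$-simplex, then $|I(S)|\leq CA^{p-n}B^n$.
\item \label{item:cochain_vertical} Let $S$ be a $(p,n+1)$-simplex. Assume that $f^j_e=f^j_{e'}$ on $|e'|$ for all $j$ whenever $e'$ is the restriction of an edge $e$ of $S$ to a facet of $\Delta^{n+1}$. Then $I(\partial S)=0$.
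\item \label{item:cochain_horizontal} Let $S$ be a $(p+1,n)$-simplex. If all defects are bounded by $\varepsilon$, then $|I(\delta S)|\leq C\varepsilon A^{p-n-1}B^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement~\eqref{item:cochain_size} is clear. Below we apply Stokes' theorem to forms built from $C^1$ functions and their differentials. This is justified by approximating the functions in $C^1$ by smooth ones.

For~\eqref{item:cochain_vertical}, put $u_i\coloneqq f^i_{e_i}\circ\sigma_{i-1}$. Then $I(\partial S)=\int_{\Delta^{n+1}}d\omega(u_1,\dots,u_p)$. Each term of the integrand contains a wedge product of $n+1$ of the forms $du_i$. Every $u_i$ is the pullback by $\sigma$ of a $C^1$ function on an open subset of $M$. Since $\dim M=n$, these products vanish.

For~\eqref{item:cochain_horizontal}, put $u^j_i\coloneqq f^j_{e_i}\circ\sigma_{i-1}$ and
\[
b_i\coloneqq\int_{\Delta^n}\omega(u^1_1,\dots,u^{i-1}_{i-1},u^i_{i+1},\dots,u^p_{p+1})\qquad\text{for }1\leq i\leq p+1.
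\]
The values of $I$ on the first and last faces in \eqref{eq:delta} are $b_1$ and $b_{p+1}$. For $1\leq i\leq p$, the $i$-th slot of the $i$-th intermediate face contains $u^i_i+u^i_{i+1}+v_i$, where $v_i$ is a defect. So the value of $I$ on this face is $b_{i+1}+b_i+c_i$, with
\[
c_i\coloneqq\int_{\Delta^n}\omega(u^1_1,\dots,u^{i-1}_{i-1},v_i,u^{i+1}_{i+2},\dots,u^p_{p+1}).
\]
The terms $b_i$ cancel in the alternating sum, and we get $I(\delta S)=\sum_{i=1}^p(-1)^ic_i$.

If $i\leq p-n$, then $v_i$ is not differentiated, and $|c_i|\leq C\varepsilon A^{p-n-1}B^n$. Otherwise $c_i=\pm\int U\,dv_i\wedge\eta$, where $U$ is a product of $p-n$ of the functions $u^j_l$ and $\eta$ is a wedge product of $n-1$ of their differentials. Integration by parts gives
\[
|c_i|\leq\Big|\int_{\Delta^n}v_i\,dU\wedge\eta\Big|+\Big|\int_{\partial\Delta^n}v_iU\eta\Big|\leq C\varepsilon\,(A^{p-n-1}B^n+A^{p-n}B^{n-1}).
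\]
Since $A\leq B$, this proves the lemma.
\end{proof}

\section{Fillings of bounded complexity}
\label{sec:fillings}

From now on, fix $s$, $a_1,\dots,a_m$ and $R$ as in Theorem~\ref{thm:generic}. Fix a countable basis of the topology of $M$, and let $\mathcal O$ be the set of finite unions of its members. Every neighbourhood of a compact subset of $M$ contains a neighbourhood belonging to $\mathcal O$.

\subsection{Fillings and their types}

Let $\mathbf y=(y^1,\dots,y^m)\in R$. By the definition of $\MQ^s$, there are a rational number $t>r$ and chains $w\in C^s_{p+1,n}$, $w'\in C^s_{p,n+1}$ and $z'\in C^t_{p,n}$ such that
\begin{equation}
\label{eq:filling}
\sum_\nu a_\nu z(y^\nu)=\delta w+\partial w'+z'.
\end{equation}
Consider the simplices occurring in $w$, in $w'$, in $z'$, and in the sums \eqref{eq:z} defining the chains $z(y^\nu)$. Add the $\delta$-faces of the simplices of $w$ and the $\partial$-faces of the simplices of $w'$. Let $E$ be the finite set of all edges of these simplices, and number its elements. Call an edge \emph{regular} if it is an edge of a simplex of $z'$.

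For each $e=(\sigma;\gamma)\in E$, use a cutoff function to choose
\[
\gamma_e\in C^s(M,\BR^D)\qquad\text{and}\qquad J_e\in C^{s-1}(M)
\]
which agree near $|e|$ with $\gamma$ and $J(\gamma)$, respectively. If $e$ is regular, choose $J_e\in C^{t-1}(M)$. These functions satisfy the following finite list of identities. Each identity holds on some set $O\in\mathcal O$, which we also choose.
\begin{enumerate}[(a)]
\item For every triangle $(e,e',e'')$ in $E$, we have $\gamma_e(O)\subset M$ and $J_{e''}=J_{e'}\circ\gamma_e+J_e$ on a set $O\supset|e|$. This is the chain rule \eqref{eq:chain_rule}.
\item Whenever $e'\in E$ is the restriction of $e\in E$ to a facet, we have $J_e=J_{e'}$ on a set $O\supset|e'|$.
\item Whenever $e\in E$ has the form $(\sigma;g_j(y^\nu))$, we have $J_e=J(g_j(y^\nu))$ on a set $O\supset|e|$.
\end{enumerate}
Finally, choose an integer $K$ which bounds all of the following:
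\begin{itemize}
\item the sums of the absolute values of the coefficients of $w$, $w'$ and $z'$;
\item the derivatives of the bases of the edges in $E$;
\item the norms $\|\gamma_e\|_s$ and $\|J_e\|_{s-1}$ for all $e$, and the norms $\|J_e\|_{t-1}$ for regular $e$.
\end{itemize}

\begin{definition}
A \emph{filling} consists of a tuple $\mathbf y\in R$ together with all of the above choices. Its \emph{type} records $t$, $K$, the number of edges, the numbers of the regular edges, and the list of identities (a)--(c). An identity is recorded by its kind, the numbers of the edges in it, the set $O$, and, in case (c), the indices $j$ and $\nu$.
\end{definition}

There are only countably many types. Two fillings of the same type may involve quite different chains. What they share is a system of functional equations on fixed open sets. We use the numbering to identify the index sets of their functions $\gamma_e$ and $J_e$.

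\subsection{Linearization}

Given labellings $y_*,y_1,y_1',\dots,y_p,y_p'$, abbreviate $g_j\coloneqq g_j(y_*)$ and put
\[
F^i_j\coloneqq J(g_j(y_i))-J(g_j(y_i'))\qquad\text{for }1\leq i,j\leq p.
\]
Define
\begin{equation}
\label{eq:P}
P(y_*;(y_i,y_i')_i)\coloneqq\sum_{\pi\in S_p}\sgn(\pi)\int_M\omega\big(F^1_{\pi(1)},\,F^2_{\pi(2)}\circ g_{\pi(1)},\,\dots,\,F^p_{\pi(p)}\circ g_{\pi(p-1)}\cdots g_{\pi(1)}\big).
\end{equation}

\begin{proposition}
\label{prop:linearization}
For every type, there are constants $C>0$ and $\kappa'>\kappa$ with the following property. For every $0<\ell\leq 1$, the fillings of this type can be partitioned into at most $\exp(C\ell^{-n})$ classes such that, if $\mathbf y_*,\mathbf y_1,\mathbf y_1',\dots,\mathbf y_p,\mathbf y_p'$ have fillings in one class, then
\begin{equation}
\label{eq:upper}
\Big|\sum_\nu a_\nu P\big(y_*^\nu;(y_i^\nu,y_i'^{\,\nu})_i\big)\Big|\leq C\ell^{\kappa'}.
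\end{equation}
\end{proposition}

\begin{proof}
Constants in this proof depend only on the type and on the data fixed earlier. Apply Lemma~\ref{lem:entropy} with exponent $s$ to the components of the maps $\gamma_e$, with exponent $s-1\geq 1$ to the functions $J_e$, and with exponent $t-1$ to the functions $J_e$ of the regular edges. The common refinement of the resulting partitions has at most $\exp(C\ell^{-n})$ classes.

Consider $2p+1$ fillings in one class. Denote their functions by $(\gamma^*_e,J^*_e)$, $(\gamma^i_e,J^i_e)$ and $(\gamma'^{\,i}_e,J'^{\,i}_e)$. From here on, $E$, $w$, $w'$ and $z'$ refer to the filling of $\mathbf y_*$. Form the cochain $I$ of \eqref{eq:I} with
\[
f^i_e\coloneqq J^i_e-J'^{\,i}_e.
\]
By construction of the partition,
\begin{equation}
\label{eq:f_bounds}
\|f^i_e\|_0\leq\ell^{s-1}\qquad\text{and}\qquad\|f^i_e\|_1\leq C\ell^{s-2}.
\end{equation}
For regular edges, the same bounds hold with $t$ in place of $s$. We evaluate $I$ on equation~\eqref{eq:filling} for $\mathbf y_*$.

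Let $(e,e',e'')$ be a triangle in $E$. The corresponding identity (a) holds for all our fillings on one set $O$, and this set contains $|e|$. On $O$ we therefore have
\[
f^i_{e''}-f^i_{e'}\circ\gamma^*_e-f^i_e=\big(J^i_{e'}\circ\gamma^i_e-J^i_{e'}\circ\gamma^*_e\big)-\big(J'^{\,i}_{e'}\circ\gamma'^{\,i}_e-J'^{\,i}_{e'}\circ\gamma^*_e\big).
\]
The functions $J^i_{e'}$ and $J'^{\,i}_{e'}$ are uniformly Lipschitz, since $s\geq 2$. The maps $\gamma^i_e$ and $\gamma'^{\,i}_e$ are within $C\ell^s$ of $\gamma^*_e$. Thus all defects are bounded by $C\ell^s$. This is one power of $\ell$ better than the bound on the functions $f^i_e$ themselves. Lemma~\ref{lem:cochain}\eqref{item:cochain_horizontal} and \eqref{eq:f_bounds} give
\[
|I(\delta w)|\leq C\ell^{s+(p-n-1)(s-1)+n(s-2)}=C\ell^{p(s-1)-n+1}.
\]
The identities (b) and Lemma~\ref{lem:cochain}\eqref{item:cochain_vertical} give $I(\partial w')=0$. Lemma~\ref{lem:cochain}\eqref{item:cochain_size}, applied to the set of regular edges, gives
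\[
|I(z')|\leq C\ell^{(p-n)(t-1)+n(t-2)}=C\ell^{p(t-1)-n}.
\]

Finally, let $e=(\sigma;g_j(y_*^\nu))\in E$. By the identities (c), we have $f^i_e=J(g_j(y_i^\nu))-J(g_j(y_i'^{\,\nu}))$ near $|e|$. Integration over $\mu$ is integration over $M$, so
\[
I(z(y_*^\nu))=P\big(y_*^\nu;(y_i^\nu,y_i'^{\,\nu})_i\big).
\]
This proves \eqref{eq:upper} with $\kappa'\coloneqq\min\{p(s-1)-n+1,\ p(t-1)-n\}$. Since $s>r-\frac1p$ and $t>r$, we have $\kappa'>p(r-1)-n=\kappa$.
\end{proof}

\section{Proof of Theorem~\ref{thm:generic}}
\label{sec:proof}

Fix a type, and let $R'\subset R$ be the set of tuples which have a filling of this type. Call the restriction of a labelling to the cells of level $k$ its \emph{$k$-pattern}. Let $\rho_k$ be the proportion of $m$-tuples of $k$-patterns which arise from elements of $R'$. Then $R'$ is contained in a closed set of measure $\rho_k$. There are countably many types, so it suffices to prove that $\rho_k\to 0$.

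Suppose instead that $\rho_k\geq\rho>0$ for infinitely many $k$. All asymptotic notation below refers to $k\to\infty$ along this sequence. Take $\kappa'$ from Proposition~\ref{prop:linearization}. Choose $0<\theta<1$ with $\theta\kappa'>\kappa$, and put $\ell\coloneqq\lambda_k^{-\theta}$.

\subsection{Many patterns with nearby fillings}

We can fix the $k$-patterns of $y^2,\dots,y^m$ in such a way that at least $\rho(p+1)^{N_k}$ different $k$-patterns of $y^1$ occur together with them in $R'$. For each of these patterns, choose one such tuple in $R'$ and one filling of the given type.

Sort the chosen tuples by the labels of all their components on the levels below $k$, and by the class of their filling in Proposition~\ref{prop:linearization}. By \eqref{eq:scales}, the number of possibilities is at most
\[
(p+1)^{m\sum_{l<k}N_l}\cdot\exp(C\lambda_k^{\theta n})=\exp(o(N_k)).
\]
Hence there is a set $\Sigma\subset\{0,\dots,p\}^{N_k}$ of density at least $\exp(-o(N_k))$, together with a tuple $\mathbf y(x)\in R'$ for each $x\in\Sigma$, such that:
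\begin{enumerate}[(i)]
\item the first component of $\mathbf y(x)$ has $k$-pattern $x$;
\item the labels of the first component on the levels $l<k$, and those of the other components on the levels $l\leq k$, do not depend on $x$;
\item all tuples $\mathbf y(x)$ have fillings in one class.
\end{enumerate}

\subsection{Choosing correlated patterns}

We define random $k$-patterns $x_1,x_1',\dots,x_p,x_p'$, making independent choices for the different cells $c$ of level $k$.

With probability $\frac2{p+1}$, declare $c$ to be \emph{active}. In this case, choose $(\xi_1,\dots,\xi_p)$ uniformly among the tuples of signs with $\xi_1\cdots\xi_p=1$, and set
\[
(x_i(c),x_i'(c))\coloneqq\begin{cases}(i,0)&\text{if }\xi_i=1,\\(0,i)&\text{if }\xi_i=-1.\end{cases}
\]
If $c$ is not active, choose $x_i(c)=x_i'(c)$ uniformly in $\{1,\dots,p\}\setminus\{i\}$ for each $i$.

Since $p\geq 2$, each sign $\xi_i$ is uniformly distributed. It follows that each of the $2p$ patterns, taken by itself, is uniformly distributed in $\{0,\dots,p\}^{N_k}$. Let $\bar x_i$ and $\bar x_i'$ be points of $\Sigma$ nearest to $x_i$ and $x_i'$ in the Hamming distance. Call a cell \emph{spoiled} if its label changes in at least one of these $2p$ replacements.

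By Lemma~\ref{lem:concentration}, the expected number of spoiled cells is $o(N_k)$. By Markov's inequality and the law of large numbers, there is an outcome with $o(N_k)$ spoiled cells and $(\frac2{p+1}+o(1))N_k$ active cells. Fix such an outcome. Put $\mathbf y_i\coloneqq\mathbf y(\bar x_i)$ and $\mathbf y_i'\coloneqq\mathbf y(\bar x_i')$, and let $\mathbf y_*$ be any of the tuples $\mathbf y(x)$.

\subsection{The contradiction}

We compute the left hand side of \eqref{eq:upper} for these tuples. The integrands in \eqref{eq:P} vanish outside the cells, and the maps $g_j$ preserve every cell. So $P$ is a sum of contributions of the individual cells. We compute each contribution on the unit cube, since the integral of an $n$-form does not depend on the coordinates. On a cell $c$ of level $l$, we have
\begin{equation}
\label{eq:F_on_cell}
F^i_j=\big(\mathbf 1_{y_i(c)=j}-\mathbf 1_{y_i'(c)=j}\big)\,J(\varphi_j^{\tau_l}),
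\end{equation}
and each $g_j$ is either $\varphi_j^{\tau_l}$ or the identity. By \eqref{eq:expansion}, such a cell contributes $O(\tau_l^p)$, uniformly in all labels.

By (ii), the cells of level $l<k$ contribute nothing. For $\nu\geq 2$, the cells of level $k$ contribute nothing either. By \eqref{eq:scales}, the cells of level $l>k$ contribute $o(N_k\tau_k^p)$ in total. It remains to consider the cells of level $k$ for $\nu=1$.

The spoiled cells contribute $o(N_k\tau_k^p)$. On a cell which is neither spoiled nor active, all functions $F^i_j$ vanish. On an active cell which is not spoiled, \eqref{eq:F_on_cell} gives
\[
F^i_i=\xi_iJ(\varphi_i^{\tau_k})\qquad\text{and}\qquad F^i_j=0\quad\text{for }j\neq i.
\]
So only the identity permutation contributes to \eqref{eq:P} on this cell. On the unit cube, the maps $g_j$ tend to the identity in $C^\infty$ as $k\to\infty$. By \eqref{eq:expansion} and \eqref{eq:beta}, the contribution is
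\[
\xi_1\cdots\xi_p\,\tau_k^p\,(\beta+o(1))=\tau_k^p\,(\beta+o(1)),
\]
uniformly in the cell. Adding all contributions, we obtain
\[
\sum_\nu a_\nu P\big(y_*^\nu;(y_i^\nu,y_i'^{\,\nu})_i\big)=\Big(\frac{2a_1\beta}{p+1}+o(1)\Big)N_k\tau_k^p.
\]
Since $a_1\beta\neq 0$, the absolute value of this expression is $\lambda_k^{-\kappa-o(1)}$ by \eqref{eq:scales}. On the other hand, (iii) and Proposition~\ref{prop:linearization} bound it by $C\lambda_k^{-\theta\kappa'}$. This is impossible for large $k$, because $\theta\kappa'>\kappa$. Hence $\rho_k\to0$, and Theorem~\ref{thm:generic} is proved. \qed

\end{document}
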